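\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\zz}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tv}[1]{\Vert #1\Vert_{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title[Cutoff for Interacting Chains]{Cutoff for Interacting Markov Chains on Spaces of Colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove cutoff for Markov chains on colorings whose coordinates interact locally, without assuming reversibility, monotonicity, or any knowledge of the stationary law. Suppose that the local rule on a torus of $n$ sites is drawn afresh at each step, and is very noisy with positive probability. Then, in every dimension, either mixing given the rules is polynomially slow, or the mixing time is $(\theta+o(1))\log n$ at every accuracy, where $1/\theta$ is a Lyapunov exponent. For nonrandom rules on graphs of subexponential growth, we show that local path coupling implies a bounded mixing window from every initial state.
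\end{abstract}

\maketitle

\section{Introduction}

Fix a finite nonempty set $N\subset\zz^d$. A \emph{paintbox} is a column-stochastic matrix $S$ with rows indexed by the colors $[k]$ and columns indexed by the patterns $[k]^N$. Let $S_1,S_2,\dotsc$ be i.i.d.\ paintboxes. The \emph{interacting cut-and-paste chain}, or ICP chain, on the torus $(\zz/L\zz)^d$ evolves as follows. Given the paintboxes and the past, the $n=L^d$ sites are recolored independently, and $X_t(v)$ is drawn from the column of $S_t$ indexed by the pattern of $X_{t-1}$ on $v+N$.

For $N=\{0\}$ these are the exchangeable Feller chains of Crane and Lalley \cite{CL}, who proved cutoff at a multiple of $\log n$ when $S_1$ has an $L^p$ density, $p>1$. Their argument rests on the conditional independence of the coordinate processes. When $S_1$ is nonrandom, the ICP chain is a general probabilistic cellular automaton. The guiding question for interacting systems is whether logarithmic mixing forces cutoff. For Glauber dynamics this was conjectured by Peres (see \cite{LS13}). Our first result answers the question for ICP chains under one condition on the paintbox law.

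Let $\tmix(\varepsilon)$ be the worst-case total variation mixing time of the ICP chain, with the paintboxes unobserved. Let $D_L(t)$ be the largest total variation distance between the laws of $X_t$ from two initial states, computed conditionally on the paintboxes. The \emph{conditional mixing time} $\tau_L$ is the least $t$ for which $\PP\{D_L(t)\le 1/2\}\ge1/2$. Finally, put $\alpha(S)=\sum_a\min_p S(a,p)$.

\begin{theorem}\label{thm:A}
Assume that $\alpha(S_1)>1-1/|N|$ with positive probability. Then exactly one of the following holds.
\begin{itemize}
\item[(i)] For some $c>0$ and all large $L$, $\tau_L>L^c$.
\item[(ii)] There is $\theta\in[0,\infty)$ such that, for every $\varepsilon\in(0,1)$,
\[
\lim_{L\to\infty}\frac{\tmix(\varepsilon)}{\log n}=\lim_{L\to\infty}\frac{\tau_L}{\log n}=\theta .
\]
\end{itemize}
In particular, if $\tau_L$ is of order $\log n$, then the ICP chains exhibit cutoff.
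\end{theorem}

The hypothesis holds for every paintbox law with full support. The noisy paintboxes may be as rare as one likes, and nothing is assumed about the others.

Our second result concerns general local chains, in discrete or continuous time, whose rules may vary from site to site. Say that such a chain \emph{heals} if two copies that differ at one site can be made to agree after time $s$, with failure probability exponentially small in $s$, by a coupling that alters the randomness only within distance $O(s)$ of that site. Local path coupling arguments prove exactly this.

\begin{theorem}\label{thm:B}
Consider a time-homogeneous local chain that heals, on a finite graph of subexponential growth. For every initial state $x$ and every $\varepsilon\le1/2$, the mixing times from $x$ satisfy
\[
t_x(\varepsilon)-t_x(1-\varepsilon)\le C\log(1/\varepsilon),
\]
where $C$ depends only on the growth bound and the healing constants.
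\end{theorem}

Thus such chains have cutoff from any sequence of initial states whose mixing times diverge. Precise versions of both results are Theorems \ref{thm:cutoff} and \ref{thm:window}. The former also gives conclusion (ii) for every nonrandom paintbox that heals.

Lubetzky and Sly proved cutoff for Ising Glauber dynamics on lattices \cite{LS13}, and for monotone and high-temperature spin systems on graphs of subexponential growth \cite{LS14}. Their information percolation method gives a bounded window from the worst initial state for the Ising model on tori at all temperatures above criticality \cite{LS16}. Yang and Sly \cite{YS} treat the high-temperature Potts model. Pedrotti and Salez \cite{PS} showed that a Poincar\'e inequality for the laws of $X_t$ bounds the window from any initial state, and verified that inequality under positive Bakry--\'Emery curvature. We use their passage from variance contraction to cutoff (Lemma \ref{lem:overlap}). The new step in Theorem \ref{thm:B} is that healing alone yields variance contraction. For Theorem \ref{thm:A} we take from \cite{CL} the idea that a Lyapunov exponent locates the cutoff, and from \cite{LS13} the idea of breaking a sparse set of relevant sites into independent clusters.

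Both theorems depend on one observation: once the randomness in suitable corridors is revealed, the effects of well-separated changes pass through independent channels. For Theorem \ref{thm:A} three further things must be shown. Fast mixing implies healing; the effect of a change at one site can be detected nearby, up to subexponential factors; and a nearly worst initial state can be chosen without knowing the paintboxes. We do not know whether logarithmic mixing implies healing, or cutoff, for every \emph{nonrandom} rule.

Section \ref{sec:info} collects facts about distances and information, and section \ref{sec:local} defines local chains and healing. Section \ref{sec:products} studies products of the random transition kernels of an ICP chain. The main theorems are proved in section \ref{sec:conv}, which ends with examples.

\section{Preliminaries: Distances and Information}\label{sec:info}

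Write $H(\mu,\nu)=\Vert\sqrt\mu-\sqrt\nu\Vert_2$ for the Hellinger metric. Recall that $\tv{\mu-\nu}\le H$, that $H^2\le2\tv{\mu-\nu}$, and that $H^2$ is subadditive over product measures. The likelihood ratio test based on $m$ independent samples errs with probability at most $e^{-mH^2/2}$. If $Z$ is a fair bit and $X$ has law $\mu$ or $\nu$ according to the value of $Z$, then the mutual information $I(Z;X)$, measured in bits, satisfies
\begin{equation}\label{eq:JS}
C^{-1}H^2(\mu,\nu)\le I(Z;X)\le CH^2(\mu,\nu)
\end{equation}
for an absolute constant $C$. This is a termwise comparison.

A \emph{channel} is a Markov kernel with a finite input set. Its \emph{diameter} is the largest total variation distance between two of its output laws. We need the following known results.

\begin{lemma}\label{lem:sdpi}
\textup{(a)} Let $Z\to X\to Y$ be a Markov chain. Then $I(Z;Y)\le\eta I(Z;X)$, where $\eta$ may be taken to be either the diameter of the channel $X\to Y$ or the largest value of $H^2$ between two of its output laws.

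\textup{(b)} Let $(X_j,Y_j)$ be finitely many independent pairs, each channel $X_j\to Y_j$ having diameter at most $\eta$. Then every bounded function $F$ of $(Y_j)_j$ satisfies $\Var\E[F\mid (X_j)_j]\le\eta\Var F$.
\end{lemma}

The diameter bounds the contraction coefficient of every $f$-divergence \cite{Cohen}. This gives the first bound in (a), and gives (b) for one pair. The Hellinger bound is in \cite{OP}, and the passage to several pairs is Witsenhausen's tensorization of maximal correlation \cite{Wit}. The next lemma is a conditional form of a comparison of Polyanskiy and Wu \cite{PW}.

\begin{lemma}\label{lem:erase}
Suppose that $Y_1,\dotsc,Y_m$ are independent given $(Z,W,X_1,\dotsc,X_m)$, and that $Y_j$ is obtained from $X_j$ through a channel, depending on $W$, of diameter at most $1/2$. Then
\[
I(Z;W,Y_1,\dotsc,Y_m)\le 2^{-m}\sum_{J\subset[m]}I(Z;W,(X_j)_{j\in J}).
\]
\end{lemma}

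\begin{proof}
Let $W'$ consist of $W$ and any of the variables $X_i,Y_i$ with $i\ne j$. The chain rule and Lemma \ref{lem:sdpi}(a), applied conditionally on $W'$, give
\[
I(Z;W',Y_j)\le I(Z;W')+\tfrac12I(Z;X_j\mid W')=\tfrac12I(Z;W')+\tfrac12I(Z;W',X_j).
\]
Apply this for $j=1,\dotsc,m$ in turn.
\end{proof}

The following argument is that of Pedrotti and Salez \cite{PS}.

\begin{lemma}\label{lem:overlap}
Let $P$ be a Markov kernel on a finite set. Suppose that $\Var_\mu Pf\le\psi\Var_{\mu P}f$ for all $f$, and likewise for $\nu$. If $\Delta=\tv{\mu-\nu}<1$, then
\[
\tv{\mu P-\nu P}^2\le\psi\,\Delta/(1-\Delta).
\]
\end{lemma}

\begin{proof}
The probability measure $\lambda=(\mu\wedge\nu)/(1-\Delta)$ has density at most $1/(1-\Delta)$ relative to $\mu$, so this density has variance at most $\Delta/(1-\Delta)$. For an indicator $f$, the Cauchy--Schwarz inequality gives $|\lambda Pf-\mu Pf|^2\le\psi\Delta/(4(1-\Delta))$. The same holds for $\nu$. Now use the triangle inequality.
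\end{proof}

\section{Preliminaries: Local Chains and Healing}\label{sec:local}

\subsection{Local chains}
Let $V$ be a graph. Write $B(v,r)$ for its balls and $A^r=\bigcup_{v\in A}B(v,r)$, and let $g$ be a nondecreasing function with $|B(v,r)|\le g(r)$ for all $v$. A \emph{local chain} on $[k]^V$ is driven by independent finite-valued random variables $U_t(v)$, called the \emph{noise}. Each $X_t(v)$ is a function, which may depend on $t$ and $v$, of the restrictions of $X_{t-1}$ and $U_t$ to $B(v,1)$. Any finite range of interaction is reduced to this case by adding edges. Note that $X_{u+s}(v)$ is determined by $X_u$ and the noise of the time interval $(u,u+s]$ on $B(v,s)$.

\begin{definition}\label{def:heal}
Fix an integer $R\ge1$. Let $\delta(u,s)=\delta_R(u,s)$ be the least number with the following property. Whenever $x,x'$ differ at a single site $v$, two copies of the noise of $(u,u+s]$ can be coupled so that they agree outside $B(v,Rs)$, and so that the chains they drive from $X_u=x$ and $X'_u=x'$ satisfy $\PP\{X_{u+s}\ne X'_{u+s}\}\le\delta(u,s)$. The chain \emph{heals}, with constants $R,K$ and $\beta>0$, if $\delta(u,s)\le Ke^{-\beta s}$ for all $u,s$.
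\end{definition}

Only the ball $B(v,(R+2)s)$ matters in this definition, so $\delta$ is determined by finite linear programs. We write $R'=R+2$.

Fix a time interval $(u,u+s]$. The \emph{record} of a finite set $A$ is the pair consisting of the restriction of $X_{u+s}$ to $A^{(R+1)s}$ and the noise of this interval on $A^{R's}\setminus A^{Rs}$.

\begin{lemma}\label{lem:record}
Let $A_1,\dotsc,A_m$ be finite sets whose neighborhoods $A_j^{R's}$ are disjoint, and let $Y_1,\dotsc,Y_m$ be their records.
\begin{itemize}
\item[(a)] $Y_j$ is a function of $X_u$ and the noise on $A_j^{R's}$. In particular, the records are independent given $X_u$.
\item[(b)] $X_{u+s}$ is a function of the records, of $X_u$ off $\bigcup A_j$, and of the noise off $\bigcup A_j^{R's}$.
\item[(c)] Changing $X_u$ on $A_j$ changes the law of $Y_j$ by at most $|A_j|\delta(u,s)$ in total variation.
\end{itemize}
\end{lemma}

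\begin{proof}
Part (a) follows from locality. For (b), if the final color of $w$ is not in a record, then $B(w,s)$ misses every $A_j^{Rs}$, so the initial colors and the noise on $B(w,s)$ are known. For (c), join the two initial states by at most $|A_j|$ single-site changes and glue the corresponding couplings. The resulting noises agree outside $A_j^{Rs}$, and the final states agree except with probability at most $|A_j|\delta(u,s)$.
\end{proof}

As in path coupling \cite{BD}, healing can be checked at a single scale.

\begin{lemma}\label{lem:onescale}
Fix $m$. Suppose that, whenever two states at time $im$ differ only at $v$, the noise of $(im,(i+1)m]$ can be coupled to agree outside $B(v,Rm)$ and to leave at most $\kappa_i$ disagreeing sites in expectation. Then $\delta_{R+1}(0,s)\le\prod_{0\le i<\lfloor s/m\rfloor}\kappa_i$.
\end{lemma}

\begin{proof}
In each interval, glue the given couplings along a shortest sequence of single-site changes joining the two current states. The expected number of disagreements is multiplied by at most $\kappa_i$. After $i$ intervals, all disagreements of colors or noise lie in $B(v,(R+1)mi)$. Use identical noise for the remaining time.
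\end{proof}

\subsection{ICP chains as local chains}
Choose $r_0\ge1$ with $N\subset[-r_0,r_0]^d$, and join two sites of $\zz^d$, or of a torus, when their $\ell^\infty$ distance is at most $r_0$. Balls are then cubes. Given the paintboxes, let the $U_t(v)$ be independent random maps $[k]^N\to[k]$, chosen as follows. With probability $\alpha(S_t)$ the map is constant, with value $a$ drawn in proportion to $\min_pS_t(a,p)$. Otherwise its values are independent, with the residual laws that make the value at $p$ have law $S_t(\cdot,p)$ overall. Applying $U_t(v)$ to the pattern on $v+N$ realizes the ICP chain, conditionally on the paintboxes, as a local chain.

The numbers $\delta(u,s)$, computed on $\zz^d$, are now functions of $S_{u+1},\dotsc,S_{u+s}$. They also apply on any torus in which $B(0,R's)$ embeds.

\begin{hypothesis}\label{hyp}
For some $R,K$ and $\beta>0$, we have $\E\,\delta_R(0,s)\le Ke^{-\beta s}$ for all $s$.
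\end{hypothesis}

\section{Products of random transition kernels}\label{sec:products}

In this section the chain is an ICP chain, on $\zz^d$ unless a torus is specified. Laws and mutual informations are conditional on the paintboxes. Constants $C,c'$ depend only on the model and may change from line to line.

\subsection{Fast mixing implies healing}

\begin{proposition}\label{prop:heal}
Assume that $\alpha(S_1)>1-1/|N|$ with positive probability. There is $c>0$ such that Hypothesis \ref{hyp} holds whenever $\tau_L\le L^c$ for infinitely many $L$.
\end{proposition}

\begin{proof}
Call $S$ \emph{noisy} if $|N|(1-\alpha(S))\le a$, where $a\in(0,1)$ is chosen so that this has probability $p>0$. Take a large $L$ with $\tau_L\le L^c$, and set
\[
s=\lceil L^{2c}\rceil,\qquad m=\lceil (d+1)\log s/\log(1/a)\rceil,\qquad T=\lfloor\sqrt L\rfloor .
\]
Since $p^{-m}$ is at most a fixed power of $s$, we can choose $c$ so small that $T\ge s^3p^{-m}$ for large $L$. We will bound $\E\,\delta_3(0,T)$.

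Cut $(0,T]$ into blocks of length $s+m$. Except with probability at most $e^{-s}$, some block ends with $m$ noisy paintboxes. Let $(u,u+s+m]$ be the first such block. Given $u$, the paintboxes $S_{u+1},\dotsc,S_{u+s}$ still have their original joint law.

Now fix the paintboxes, and two initial states differing only at $0$. Use identical noise up to time $u$, so that $X_u$ and $X'_u$ agree outside $B(0,T)$. Also use identical noise after time $u+s$, and reveal it. Call a site $w_0$ \emph{relevant} if there are $w_1,\dotsc,w_m$ such that $w_{i-1}\in w_i+N$ and $U_{u+s+i}(w_i)$ is nonconstant for every $i$. The state at time $u+s+m$ depends on $X_{u+s}$ only through the relevant sites. A site is relevant with probability at most $a^m\le s^{-d-1}$, and its relevance depends only on the noise within distance $m\le s$.

Link relevant sites at distance at most $2s$. Let $\mathcal C$ be the union of the resulting clusters that meet $B(0,T+s)$. We claim that
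\begin{equation}\label{eq:peierls}
\PP\{\mathcal C\not\subset B(0,2T)\}\le e^{-s}.
\end{equation}
Tile $\zz^d$ by cubes of side $s$. Each contains a relevant site with probability at most $1/s$, and these events have a bounded range of dependence. Since $T-s\ge s^2$, the event in \eqref{eq:peierls} produces a self-avoiding sequence of $\lceil c's\rceil$ occupied cubes, with bounded steps, starting in $B(0,2T)$. There are at most $CT^dC^{s}$ such sequences. A fixed fraction of the cubes in any one of them are independent, so all its cubes are occupied with probability at most $s^{-c's}$. As $T$ is at most a fixed power of $s$, this proves \eqref{eq:peierls}.

If $\mathcal C\not\subset B(0,2T)$, use identical noise throughout. Otherwise, the restriction of $X_{u+s}$ to $\mathcal C$ is determined by $X_u$ and the noise on $\mathcal C^s\subset B(0,3T)$, and this ball embeds in the torus of side $L$. The laws of the two restrictions are therefore within distance $D_L(s)$, computed from $S_{u+1},\dotsc,S_{u+s}$. Couple the noise of $(u,u+s]$ on $\mathcal C^s$ so as to realize an optimal coupling of these restrictions, and use identical independent noise elsewhere. A relevant site $w\notin\mathcal C$ has $B(w,s)$ disjoint from both $\mathcal C^s$ and $B(0,T)$, so it receives the same color in the two chains. Hence the chains coalesce if they agree on $\mathcal C$.

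The diameter of a product of kernels is submultiplicative, and $\E D_L(\tau_L)\le3/4$. It follows that
\[
\E\,\delta_3(0,T)\le2e^{-s}+(3/4)^{\lfloor L^c\rfloor}.
\]
A failed coupling leaves at most $|B(0,4T)|$ disagreements. For large $L$, Lemma \ref{lem:onescale} thus applies, with intervals of length $T$, to i.i.d.\ variables $\kappa_i=|B(0,4T)|\delta_3(iT,T)$ of mean at most $1/2$. This gives Hypothesis \ref{hyp}.
\end{proof}

\subsection{The Lyapunov exponent}
Assume Hypothesis \ref{hyp} for the rest of the section. Let $h(u,t)$ be the supremum of $H^2$ between the laws of $X_{u+t}$ given two values of $X_u$ that differ at one site. It is measurable, being the increasing limit of the same quantity for finite boxes.

\begin{proposition}\label{prop:lyap}
There is a constant $\gamma\in(0,\infty]$ such that $t^{-1}\log h(0,t)\to-\gamma$ in probability.
\end{proposition}

\begin{proof}
We first show that, for $s\ge1$,
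\begin{equation}\label{eq:submult}
h(u,s+t)\le Cs^{2d}\,h(u,s)\,h(u+s,t).
\end{equation}
Let a fair bit $Z$ choose between two values of $X_u$ that differ only at $0$. Put $A=B(0,s)$, and let $W$ be the restriction of $X_{u+s}$ to the complement of $A$. Then $W$ is independent of $Z$. Given $W$, consider the channel from $X_{u+s}|_A$ to $X_{u+s+t}$. By the triangle inequality, any two of its output laws have $H^2\le\eta:=|A|^2h(u+s,t)$. Lemma \ref{lem:sdpi}(a) gives
\[
I(Z;X_{u+s+t})\le I(Z;X_{u+s+t}\mid W)\le\eta\, I(Z;X_{u+s}\mid W)=\eta\, I(Z;X_{u+s}),
\]
and \eqref{eq:submult} follows from \eqref{eq:JS}.

Define $-\gamma=\inf_m m^{-1}\E\log(Cm^{2d}h(0,m))$. Since $h\le2\delta$, we have $\gamma\ge\beta$. Iterating \eqref{eq:submult} gives
\[
h(0,t)\le2\prod_{0\le i<\lfloor t/m\rfloor}Cm^{2d}h(im,m),
\]
so $\limsup t^{-1}\log h(0,t)\le-\gamma$ almost surely, by the strong law. If $\gamma=\infty$ we are done. Otherwise the variables $\gamma+t^{-1}\log h(0,t)$ are uniformly bounded above, so their positive parts tend to $0$ in $L^1$. Their means are at least $-t^{-1}\log(Ct^{2d})$, by the definition of $\gamma$. Hence they tend to $0$ in $L^1$.
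\end{proof}

\subsection{Localization}
The upper bound on the mixing time requires that we reveal the distant noise. The lower bound requires that we ignore the distant colors. We now show that neither changes the exponent.

Given $t$, set $s=\lceil\sqrt t\rceil$, $r_j=(2R'+3)jt$, and $\rho=r_{t^2+1}$. Let $h^-(t)$ be the supremum of $H^2$ between the laws of $X_t|_{B(0,\rho)}$ from two initial states that differ only at $0$. Let $h^+(t)$ be the same supremum for the pair consisting of $X_{t+s}$ and all the noise of $(0,t+s]$ outside $B(0,\rho)$.

\begin{proposition}\label{prop:local}
Both $t^{-1}\log h^-(t)$ and $t^{-1}\log h^+(t)$ converge in probability to $-\gamma$.
\end{proposition}

\begin{proof}
Clearly $h^-(t)\le h(0,t)$ and $h(0,t+s)\le h^+(t)$. It therefore suffices to prove that, with probability tending to $1$,
\begin{equation}\label{eq:sandwich}
h^+(t)\le Ch^-(t)+C2^{-t^2}.
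\end{equation}
Consider the shells $A_j=B(0,r_j+2t)\setminus B(0,r_j)$ for $1\le j\le t^2$. Their neighborhoods $A_j^{R's}$ are disjoint and lie in $B(0,\rho)$. By Hypothesis \ref{hyp}, $|B(0,\rho)|\delta(t,s)\le1/2$ with probability tending to $1$. Assume that this is so.

Let a fair bit $Z$ choose the initial state. Let $W$ consist of $X_t$ off the shells and the noise of $(0,t]$ outside $B(0,\rho)$. By Lemma \ref{lem:record}(b), the observation defining $h^+$ is a function of $W$, the records of the shells for $(t,t+s]$, and independent noise. By Lemmas \ref{lem:record} and \ref{lem:erase}, its mutual information with $Z$ is at most
\[
2^{-t^2}\sum_{J\subset[t^2]}I\bigl(Z;W,(X_t|_{A_j})_{j\in J}\bigr).
\]
The summand with $J=[t^2]$ is at most $1$. In any other summand some shell $A_j$ is unobserved. What is observed inside that shell depends on $Z$ and the noise on $B(0,r_j+t)$. What is observed outside depends only on the noise off that ball, so it can be discarded. The summand is thus at most $I(Z;X_t|_{B(0,\rho)})$. Now \eqref{eq:sandwich} follows from \eqref{eq:JS}.
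\end{proof}

\subsection{A small set of initial states}
The initial states that attain $h^-(t)$ depend on the paintboxes, and there are far too many candidates to try them all. This difficulty is absent when $N=\{0\}$. We remove it by showing that products of the transition kernels are extremely close to matrices of small rank. Let $Q_x$ be the law of $X_t|_{B(0,\rho)}$ from the initial state $x$. It depends only on the restriction of $x$ to $\Lambda=B(0,\rho+t)$.

\begin{proposition}\label{prop:few}
Assume $\gamma<\infty$. There are nonrandom sets $\mathcal X=\mathcal X_t\subset[k]^\Lambda$, of size $e^{o(t)}$, such that
\[
t^{-1}\log\max_{y,y'\in\mathcal X}H^2(Q_y,Q_{y'})\to-\gamma\quad\text{in probability.}
\]
\end{proposition}

\begin{proof}
Work on a torus $\TT$ of side $O(t^3)$ in which $\Lambda$ embeds. Kernels act on functions, and their norm is the largest $\ell^1$ norm of a row. In this proof put $s=\lceil\log^2t\rceil$ and $q=\lceil t^{2/3}\rceil$.

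\smallskip
(A) \emph{Approximation by small rank.} For an integer $b$, take a maximal set $\mathcal N\subset\TT$ of points at mutual distances greater than $b$. The balls $B(z,b)$, $z\in\mathcal N$, cover $\TT$. By a volume count, $\mathcal N$ can be split into $M$ classes $\mathcal N_1,\dotsc,\mathcal N_M$, with $M$ independent of $b$ and $t$, so that distances within a class exceed $6b$. Take $b=(M+R')s$ and $t_0=qMs$. Let $\Omega_t$ be the event that $\delta(u,s)\le e^{-\beta s/2}$ for all $u\le t_0-s$. It depends only on $S_1,\dotsc,S_{t_0}$, and $\PP(\Omega_t)\to1$. Assume that it occurs, and put $\eta=2|\TT|e^{-\beta s/2}$.

Let $P_1,\dotsc,P_M$ be the kernels of $M$ consecutive intervals of length $s$ in $(0,t_0]$. Let $O_zf(x)$ be the value of $f$ at the state obtained from $x$ by giving color $1$ to all of $B(z,2b)$. For $J\subset\mathcal N$ put
\[
T_{i,J}=\prod_{z\in\mathcal N_i\cap J}(1-O_z)\prod_{z\in\mathcal N_i\setminus J}O_z\;P_i,\qquad T_J=T_{1,J}\cdots T_{M,J}.
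\]
Then $P_1\cdots P_M=\sum_JT_J$. Apply Lemma \ref{lem:record} to the balls $B(z,2b)$, $z\in\mathcal N_i$. It expresses $T_{i,J}f(x)$ as the integral of a function bounded by $\Vert f\Vert_\infty$ against a product of measures, one for each record. The factor at $z\notin J$ is a probability measure. The factor at $z\in J$ is a difference of two, of total mass at most $\eta$ in absolute value. Hence $\Vert T_J\Vert\le\eta^{|J|}$.

If $z\in\mathcal N_i\setminus J$, then functions in the range of $T_{i,J}$ do not depend on the colors in $B(z,2b)$. Each factor further to the left reduces this radius by at most $s$. So $T_Jf$ does not depend on $B(z,b)$ for any $z\notin J$, and is therefore a function of the colors in $\bigcup_{z\in J}B(z,b)$. Separating the terms with $|J|\le q$ from the others, we obtain $P_1\cdots P_M=G+E$, where for large $t$
\[
\operatorname{rank}G\le\bigl(1+|\TT|k^{Cb^d}\bigr)^q=e^{o(t)},\qquad \Vert E\Vert\le\sum_{j>q}(\eta|\TT|)^j\le e^{-q}.
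\]
The kernel $P_S$ of the first $t_0$ steps, where $S=(S_1,\dotsc,S_{t_0})$, is a product of $q$ such sums $G_i+E_i$. Expand it, and group the terms according to the first $G_i$ that occurs. This gives, for every $S\in\Omega_t$,
\begin{equation}\label{eq:lowrank}
P_S=G_S+E_S,\qquad\operatorname{rank}G_S\le e^{o(t)},\qquad\Vert E_S\Vert\le e^{-q^2}.
\end{equation}

\smallskip
(B) \emph{Removing the dependence on $S$.} A bounded set that spans a space of dimension $D$ contains $D$ elements of which all its elements are linear combinations with coefficients in $[-2,2]$. (Choose them with at least half the supremal determinant and use Cramer's rule. This is a barycentric spanner \cite{AK}.)

The entries of $P_S$ are polynomials of degree at most $t_0|\TT|$ in $O(t_0)$ variables. So the matrices $P_S$, $S\in\Omega_t$, span a space of dimension $D\le e^{O(t_0\log t)}=e^{o(t)}$. Choose a spanner $P_{S^1},\dotsc,P_{S^D}$ for them. By \eqref{eq:lowrank}, the vectors
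\[
\bigl(1,G_{S^1}(x,\cdot),\dotsc,G_{S^D}(x,\cdot)\bigr),\qquad x\in[k]^{\TT},
\]
span a space of dimension $e^{o(t)}$. Let $\mathcal X$ index a spanner for these vectors. For each $x$ we obtain coefficients $c_y\in[-2,2]$ with $\sum_{y\in\mathcal X}c_y=1$ such that, for all $S\in\Omega_t$,
\[
\Bigl\Vert P_S(x,\cdot)-\sum_yc_yP_S(y,\cdot)\Bigr\Vert_1\le\zeta:=2D(1+2|\mathcal X|)e^{-q^2}.
\]
Running the remaining $t-t_0$ steps and restricting to $B(0,\rho)$ cannot increase this norm. Thus $\tilde Q=\sum_yc_yQ_y$ satisfies $\Vert Q_x-\tilde Q\Vert_1\le\zeta$.

\smallskip
(C) \emph{Hellinger distance.} Let $\overline Q$ and $\underline Q$ be the pointwise maximum and minimum of the $Q_y$, $y\in\mathcal X$, and let $H_*=\max_{y,y'}H(Q_y,Q_{y'})$. Since $\sum c_y=1$, we have $|\tilde Q-\overline Q|\le2|\mathcal X|(\overline Q-\underline Q)$ pointwise. The positive part $\tilde Q_+$ therefore satisfies
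\[
\bigl|\tilde Q_+^{1/2}-\overline Q^{1/2}\bigr|\le4|\mathcal X|\bigl(\overline Q^{1/2}-\underline Q^{1/2}\bigr).
\]
The right side has $\ell^2$ norm at most $4|\mathcal X|^2H_*$. Also $\Vert Q_x^{1/2}-\tilde Q_+^{1/2}\Vert_2\le\sqrt\zeta$. Applying these bounds to two initial states gives, on $\Omega_t$,
\[
\sqrt{h^-(t)}\le2\sqrt\zeta+8|\mathcal X|^2H_*.
\]
Conversely, $H_*\le|\Lambda|\sqrt{h^-(t)}+|\Lambda|\sqrt{h(0,t)}$ by the triangle inequality along single-site changes. Since $\zeta\le e^{-t^{4/3}+o(t)}$, Propositions \ref{prop:lyap} and \ref{prop:local} complete the proof, once the elements of $\mathcal X$ are restricted to $\Lambda$.
\end{proof}

\section{Convergence to stationarity}\label{sec:conv}

\subsection{Mixing rate and cutoff for ICP chains}

\begin{theorem}\label{thm:cutoff}
Assume Hypothesis \ref{hyp}, and let $\gamma$ be as in Proposition \ref{prop:lyap}. For large $L$ the ICP chain has a unique stationary law $\pi$. For every $\varepsilon\in(0,1)$, both $\tmix(\varepsilon)/\log n$ and $\tau_L/\log n$ converge to $\theta=1/\gamma$.
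\end{theorem}

Together with Proposition \ref{prop:heal}, this proves Theorem \ref{thm:A}.

\begin{proof}[Proof of the upper bound]
Fix $\eta>0$, and let $t=\lceil(\theta+\eta)\log n\rceil$ and $T=t+\lceil\sqrt t\rceil$. Split the torus into $O(t^{3d})$ classes, in each of which distances exceed $2(\rho+R'T)$.

Fix the paintboxes, and take two initial states that differ only within one class. Apply Lemma \ref{lem:record} on $(0,T]$ to the balls $B(v,\rho)$ centered in that class. The records are independent under either initial state. The record at $v$ is a function of $X_T$ and the noise outside $B(v,\rho)$, and it depends on no initial disagreement other than the one at $v$. Its two laws therefore have $H^2\le h^+(t)$. By Lemma \ref{lem:record}(b) and subadditivity, the two laws of $X_T$ have $H^2\le nh^+(t)$. Changing one class at a time, we get
\[
D_L(T)\le Ct^{3d}\sqrt{nh^+(t)}.
\]
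This tends to $0$ in probability, by Proposition \ref{prop:local}. Unconditional laws from two initial states are within distance $\E D_L(T)\to0$. Uniqueness of $\pi$ and both upper bounds follow.
\end{proof}

\begin{proof}[Proof of the lower bound]
We may assume $\gamma<\infty$. Fix $\eta\in(0,1/2)$ and let $t=\lfloor(1-2\eta)\theta\log n\rfloor$. Call $(S_1,\dotsc,S_t)$ \emph{good} if $H^2(Q_y,Q_{y'})\ge n^{-1+\eta}$ for some $y,y'\in\mathcal X$. By Proposition \ref{prop:few}, this has probability tending to $1$.

The torus contains at least $c'nt^{-3d}$ disjoint translates of $\Lambda$. Since $|\mathcal X|=n^{o(1)}$, we can divide them into groups, indexed by $(i,y,y')\in[t^3]\times\mathcal X^2$, of at least $n^{1-\eta/2}$ translates each. For a \emph{message} $b\in\{0,1\}^{t^3}$, define an initial state $x_b$ as follows. Fill each translate in the group $(i,y,y')$ with $y$ if $b_i=0$, and with $y'$ if $b_i=1$. Give color $1$ to all remaining sites.

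Given the paintboxes, the final colors on the central balls of radius $\rho$ of the different translates are independent. For a good sequence, apply likelihood ratio tests to the groups belonging to a well-separated pair $y,y'$. This gives a decoder that recovers any message from $X_t$ with error probability at most $t^3\exp(-n^{\eta/2}/2)$. In particular $D_L(t)\to1$ in probability, which proves the lower bound for $\tau_L$.

The decoder depends on the paintboxes, but a short list of decoders suffices. Partition the space of sequences $(S_1,\dotsc,S_t)$ into $n^{O(t)}\le2^{Ct^2}$ cells, in each of which every entry varies by at most $n^{-2}$. Two sequences in one cell give laws of $X_t$ within distance $kt/n$. In each cell that contains a good sequence, choose one and keep its decoder. Let $A_b$ be the set of states that at least one of these decoders maps to $b$. Then, averaging over the paintboxes,
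\[
\min_b\PP\{X_t\in A_b\mid X_0=x_b\}\to1 .
\]
On the other hand, each state lies in at most $2^{Ct^2}$ of the $2^{t^3}$ sets $A_b$. Hence some $b$ has $\pi(A_b)\le2^{Ct^2-t^3}\to0$. The distance to stationarity from this $x_b$ tends to $1$.
\end{proof}

\subsection{The mixing window}
We return to general local chains, and now allow continuous time. In a \emph{continuous-time local chain}, each site $v$ has a Poisson clock of rate one. At each ring an independent random map $[k]^{B(v,1)}\to[k]^{B(v,1)}$, whose law depends only on $v$, is applied to the state. The noise is the Poisson process of rings marked with these maps. Definition \ref{def:heal} applies unchanged.

\begin{theorem}\label{thm:window}
Consider a local chain on a finite graph, in discrete or continuous time, that heals with constants $R,K,\beta$. Assume that $\log g(r)=o(r)$. There are $C,c>0$, depending only on $g,R,K,\beta$, such that for every nonrandom initial state, every function $f$, and all $s,t$,
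\begin{equation}\label{eq:var}
\Var\E[f(X_{t+s})\mid X_t]\le Ce^{-cs}\Var f(X_{t+s}).
\end{equation}
Let $\Delta(t)$ be the total variation distance at time $t$ between the chains from two nonrandom initial states or, in the time-homogeneous case, between one such chain and the stationary law. If $\Delta(t)<1$, then
\begin{equation}\label{eq:window}
\Delta(t+s)^2\le Ce^{-cs}\,\frac{\Delta(t)}{1-\Delta(t)}.
\end{equation}
\end{theorem}

Inequality \eqref{eq:window} follows from \eqref{eq:var} and Lemma \ref{lem:overlap}. For the stationary law $\pi$, note that any two laws at time $t$ are within $|V|Ke^{-\beta t}$. So the chain converges to $\pi$, and letting $t\to\infty$ extends \eqref{eq:var} to the stationary chain. Theorem \ref{thm:B} follows: if $\Delta(t)\le1-\varepsilon$, then $\Delta(t+s)\le\varepsilon$ as soon as $Ce^{-cs}\le\varepsilon^3$.

It remains to prove \eqref{eq:var}. We may assume $s\ge1$. Put $T=t+s$ and $F=f(X_T)$.

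\begin{proof}[Proof of \eqref{eq:var} in discrete time]
We reveal the noise up to time $t$ in batches, in order of time, and bound each martingale increment of $F$. At time $u=T-m$, split $V$ into at most $g(2R'm+2)$ classes, in each of which distances exceed $2R'm+2$. A batch $\xi=(U_u(v))_v$ is the noise at time $u$ in one class.

For $v$ in this class, let $A_v=B(v,1)$, and let $Y_v$ be its record for $(u,T]$. Let $\mathcal G$ be generated by all the noise up to time $u$ other than $\xi$, together with the later noise off $\bigcup A_v^{R'm}$. Given $\mathcal G$, the variable $\xi_v$ affects $X_u$ only on $A_v$. By Lemma \ref{lem:record}, conditionally on $\mathcal G$, the pairs $(\xi_v,Y_v)$ are independent, each channel $\xi_v\to Y_v$ has diameter at most $g(1)\delta(u,m)$, and $F$ is a function of the records. Lemma \ref{lem:sdpi}(b) gives
\[
\E\bigl(\E[F\mid\mathcal G,\xi]-\E[F\mid\mathcal G]\bigr)^2\le g(1)\delta(u,m)\Var F.
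\]
Let $\mathcal H\subset\mathcal G$ be generated by the earlier batches. Since $\xi$ is independent of $\mathcal G$, the increment $\E[F\mid\mathcal H,\xi]-\E[F\mid\mathcal H]$ is the conditional expectation, given $\mathcal H$ and $\xi$, of the difference on the left. So it obeys the same bound. Summing over the batches,
\[
\Var\E[F\mid X_t]\le g(1)\sum_{m\ge s}g(2R'm+2)Ke^{-\beta m}\,\Var F.
\]
Since $g$ is subexponential, this proves \eqref{eq:var}.
\end{proof}

In continuous time influence has no strict speed limit, and we replace records by weights.

\begin{lemma}\label{lem:weights}
For each integer $m\ge1$ there are $\rho\le Cm$ and $\eta\le Ce^{-cm}$ with the following property. If $x,x'$ agree off $B(v,1)$, there are $[0,1]$-valued functions $\sigma,\sigma'$ of the noise of $(0,m]$ on $B(v,\rho)$ such that $\E\sigma=\E\sigma'\le\eta$ and, for every $\varphi$,
\[
\E_{x'}\varphi(X_m)-\E_x\varphi(X_m)=\E_{x'}[\varphi(X_m)\sigma']-\E_x[\varphi(X_m)\sigma].
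\]
\end{lemma}

\begin{proof}
Put $r=Rm+1$, $j=\lceil e^2g(2)m\rceil$ and $\rho=r+4j+4$. By gluing, there is a coupling $(U,U')$ of the noises that agrees outside $B(v,r)$ and has $\PP\{X_m\ne X'_m\}\le g(1)Ke^{-\beta m}$.

A \emph{string} is a sequence of rings at increasing times whose consecutive sites are within distance $2$. Influence travels only along strings. The expected number of strings of $j$ rings in $B(v,\rho)$ is at most $g(\rho)(g(2)m)^j/j!\le g(\rho)e^{-j}$. Let $\hat X,\hat X'$ be the chains obtained by deleting all rings outside $B(v,\rho)$. Let $\mathcal B$ be the event that $\hat X_m\ne\hat X'_m$, or that $U$ or $U'$ has a string of $j$ rings in $B(v,\rho)$.

Suppose that there is no such string. Then the two copies agree outside $B(v,r+2j+2)$, with or without the deletion, and the deletion affects no color inside that ball. So $X_m=X_m'$ if and only if $\hat X_m=\hat X'_m$. Consequently $X_m=X'_m$ off $\mathcal B$, and
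\[
\PP(\mathcal B)\le\eta:=g(1)Ke^{-\beta m}+2g(\rho)e^{-j}.
\]
Both conclusions persist if the noise outside $B(v,\rho)$ is replaced by a common independent copy. After doing so, take $\sigma=\PP(\mathcal B\mid U)$ and $\sigma'=\PP(\mathcal B\mid U')$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:var} in continuous time]
Let $U$ be the noise, $\lambda$ its intensity, and $P_u$ the semigroup. For a possible marked ring $p$ at time $u$, let $px$ be the result of applying it to $x$, and put
\[
a_p=P_{T-u}f(pX_{u-})-P_{T-u}f(X_{u-}).
\]
The quadratic variation of the martingale $P_{T-u}f(X_u)$ gives
\begin{equation}\label{eq:qv}
\Var\E[F\mid X_t]=\E\int_{u\le t}a_p^2\,\lambda(dp).
\end{equation}
Fix an integer $m\ge\lfloor s\rfloor$, and take $\rho,\eta$ from Lemma \ref{lem:weights}. Let $\mathcal R_v$ be the set of possible rings at $v$ with $u\le t$ and $m\le T-u<m+1$. Put $A_v=\E\int_{\mathcal R_v}a_p^2\,\lambda(dp)$.

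For $p\in\mathcal R_v$, let $\sigma_p,\sigma'_p$ be the weights for $x=X_{u-}$ and $x'=px$, evaluated on the noise of $(u,u+m]$. Then $a_p$ is the conditional expectation, given the past before $u$, of $F(U\cup\{p\})\sigma'_p-F(U)\sigma_p$. Define
\[
W_v=\sum_{p\in U\cap\mathcal R_v}a_p\sigma'_p-\int_{\mathcal R_v}a_p\sigma_p\,\lambda(dp).
\]
Adding the point $p$ to $U$ changes none of $a_p,\sigma_p,\sigma'_p$. The Mecke formula \cite{LP}, which states that $\E\sum_{p\in U}\phi(p,U)=\int\E\phi(p,U\cup\{p\})\,\lambda(dp)$, therefore gives
\[
\E W_v=0,\qquad\E[FW_v]=A_v.
\]

Next, $W_v$ and $W_w$ are orthogonal if $B(v,\rho)$ and $B(w,\rho)$ are disjoint. To see this, split their product according to which of the two rings is later. The part in which $q\in\mathcal R_w$ is later has expectation
\[
\int_{\mathcal R_w}\E\bigl[W_v^{<q}\,a_q(\sigma'_q-\sigma_q)\bigr]\,\lambda(dq),
\]
where $W_v^{<q}$ is the contribution to $W_v$ from times before that of $q$. Condition on the past before $q$ and on all the noise in $B(v,\rho)$. This determines $W_v^{<q}a_q$ and leaves $\sigma'_q-\sigma_q$ with mean zero. The other part vanishes by symmetry.

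To bound $\E W_v^2$, let $N_p$ count the points of $U\cap\mathcal R_v$ later than $p$. By Cauchy--Schwarz and $\sum_i i^{-2}<2$,
\[
W_v^2\le4\sum_{p\in U\cap\mathcal R_v}a_p^2\sigma'_p(1+N_p)^2+2\int_{\mathcal R_v}a_p^2\sigma_p\,\lambda(dp).
\]
Given the past, $N_p$ is Poisson with mean at most $1$, so $\sigma'_p(1+N_p)^2$ has conditional mean at most $C\sqrt\eta$. The Mecke formula now yields $\E W_v^2\le C\sqrt\eta\,A_v$.

Sum over a class of sites with disjoint balls $B(v,\rho)$, and write $W=\sum W_v$ and $A=\sum A_v$. Then
\[
A^2=\operatorname{Cov}(F,W)^2\le C\sqrt\eta\,A\Var F,
\]
so $A\le C\sqrt\eta\Var F$. The graph splits into at most $g(2\rho)$ such classes. Summing over the classes and over $m$ in \eqref{eq:qv} proves \eqref{eq:var}.
\end{proof}

\subsection{Examples}

\begin{example}[\emph{Path coupling}]
Suppose that site $w$ is recolored according to a law depending on the colors in $B(w,1)$. Let $c(w,v)$ be the largest total variation change in this law caused by changing the color of $v$. Assume the Dobrushin--Shlosman condition $\kappa=\sup_v\sum_wc(w,v)<1$.

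For simultaneous updates, the chain heals by Lemma \ref{lem:onescale} with $m=1$. In continuous time, use the same clocks and couple each update optimally. The expected number of disagreements is then at most $e^{-(1-\kappa)s}$. Forcing the noises to agree outside $B(v,Rs)$ matters only if a string crosses that ball, which is exponentially unlikely for large $R$. So Theorem \ref{thm:B} applies in both cases. This includes nonreversible rules, and rules with hard constraints such as Glauber dynamics for proper colorings with $k$ greater than twice the maximum degree.
\end{example}

\begin{example}[\emph{Attractive systems}]
Consider a translation-invariant local chain on $\zz^d$ whose random maps are monotone. Suppose that the chains from the largest and smallest states disagree at the origin with probability at most $Ce^{-ct}$. Under identical noise, one disagreement leaves at most $Ct^de^{-c't}$ disagreements in expectation. For some $t$ this is less than $1/2$, on $\zz^d$ and hence on all large tori. The worst-case expected number is submultiplicative in $t$, so the chains on large tori heal with uniform constants.

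Theorem \ref{thm:B} therefore gives a bounded window from \emph{every} initial state for Ising Glauber dynamics at all temperatures above criticality, and for the subcritical contact process. The required exponential convergence is proved in \cite{MO} (see also \cite{LS16}) and in \cite{BG}, respectively.
\end{example}

\begin{example}[\emph{No interaction}]
Let $N=\{0\}$, and suppose that $S_m\cdots S_1$ has positive entries with positive probability. Lemma \ref{lem:onescale} applies with $\kappa_i$ equal to the diameters of the successive products of $m$ paintboxes, so Hypothesis \ref{hyp} holds. Thus Theorem \ref{thm:cutoff} needs no density assumption. When the density assumption of \cite{CL} does hold, $\theta$ is the constant $-1/(2\log\lambda_1)$ found there.
\end{example}

\begin{example}[\emph{Positivity of $\theta$}]
The value $\theta=0$ does occur. If $S_1$ has identical columns with positive probability, the chain mixes in bounded time.

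Here is a condition that excludes it. Let $k=2$, and let $e$ be a vertex of the convex hull of $N$. Suppose that changing the color at $e$ from $1$ to $2$ moves $S(2,p)$ by at least $\omega(S)$, in a direction that does not depend on the rest of the pattern $p$. Suppose also that $\E\log\omega(S_1)>-\infty$.

Start two chains that differ at $0$, and drive them by common uniform variables. Because $e$ is a vertex, the patterns read by the site $-te$ at time $t$ can differ only at $-(t-1)e$. The disagreement thus survives along this ray with probability at least $\prod_{i\le t}\omega(S_i)$, with a sign determined by the paintboxes. Hence $h(0,t)\ge\prod_{i\le t}\omega(S_i)^2$, and $\gamma\le-2\E\log\omega(S_1)<\infty$. For such paintboxes, Theorem \ref{thm:cutoff} gives cutoff at a positive multiple of $\log n$.
\end{example}

\end{document}
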